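\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathcal P}\newcommand{\CW}{\mathcal W}\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title[Multidimensional polynomial patterns over the integers]{Multidimensional polynomial patterns over the integers: bounds, counting estimates and multiscale norm control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subset of $[N]^D$ lacking the progression $x,\ x+v_1p_1(n),\ \ldots,\ x+v_\ell p_\ell(n)$ has density $O((\log\log N)^{-c})$ whenever the polynomials $p_j$ are linearly independent and have zero constant terms. This is the integer counterpart of a theorem of Kuca over finite fields. It follows from an effective popular difference theorem for all jointly intersective, block independent families of vector polynomials. We also show that the power saving available over finite fields is false over the integers. The main obstacle is that the structure detected by such a progression can be much shorter than the progression itself. We overcome it with (1) a comparison of dual functions at widely separated scales, (2) a form of degree lowering that is itself a round of box norm smoothing, and (3) a smoothing argument in which a polynomial phase takes the place of a missing function.
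\end{abstract}

\maketitle

\section{Introduction}

Gowers \cite{Go01} asked for reasonable bounds in the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL96}. A basic class for this problem consists of the progressions
\begin{equation}\label{E:prog}
x,\ x+v_1p_1(n),\ \ldots,\ x+v_\ell p_\ell(n)
\end{equation}
with $v_j\in\Z^D$ nonzero and $p_j\in\Z[n]$ linearly independent. Over $\F_p$ these are well understood. Power-saving bounds were proved by Peluse \cite{Pel19} for $D=1$ and by Kuca \cite{Ku24} for all $D$, and He and Shao \cite{HS26} have recently extended them to vector polynomials.

Over the integers the picture is far less complete. For $D=1$, polynomials of distinct degrees were treated by Peluse and Prendiville \cite{PP22,PP24}, Peluse \cite{Pel20}, and Shao and Wang \cite{SW25}. For $D>1$, Peluse, Prendiville and Shao \cite{PPS24} and Guo, Miao and Zhan \cite{GMZ26} treated monomials of distinct degrees. The bounds in \cite{AS25,BGS26,KKLb,PSS23,Pre17} concern linearly dependent polynomials. We know of no published bound even for
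\begin{equation}\label{E:model}
(x_1,x_2),\ (x_1+n^2,x_2),\ (x_1,x_2+n^2+n),
\end{equation}
the model example of \cite{Ku24}. Our first result covers the whole class.

\begin{theorem}\label{T:bounds}
Let $d,D\in\N$. There exists $c=c(d,D)>0$ with the following property. Let $v_1,\ldots,v_\ell\in\Z^D$ be nonzero, and let $p_1,\ldots,p_\ell\in\Z[n]$ be linearly independent polynomials of degree at most $d$ with zero constant terms. Then for all sufficiently large $N$, every subset of $[N]^D$ with at least $N^D(\log\log N)^{-c}$ elements contains a progression \eqref{E:prog} whose points are distinct.
\end{theorem}

We prove a stronger statement. For $P\in\Q[n]^D$, let $V(P)\subseteq\Q^D$ be the span of its coefficient vectors and $W(P)\subseteq\Q[n]$ the span of its coordinates. These spaces have the same dimension. Following \cite{HS26}, we call nonzero $P_1,\ldots,P_\ell\in\Z[n]^D$ \emph{block independent} if the sum $W(P_1)+\cdots+W(P_\ell)$ is direct. For $P_j=v_jp_j$ this is linear independence of the $p_j$. The family is \emph{jointly intersective} if its coordinates have a common root modulo every positive integer.

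\begin{theorem}\label{T:popular}
Let $d,D\in\N$. There exists $C=C(d,D)$ with the following property. Let $P_1,\ldots,P_\ell\in\Z[n]^D$ be block independent and jointly intersective, of degree at most $d$, and let $\eps>0$ be sufficiently small in terms of them. If $N\geq\exp\exp(\eps^{-C})$ and $A\subseteq[N]^D$ has density $\alpha$, then there exists $n\in\N$ such that $0,P_1(n),\ldots,P_\ell(n)$ are distinct and
\[
|\{x\in A:\ x+P_1(n),\ldots,x+P_\ell(n)\in A\}|\geq(\alpha^{\ell+1}-\eps)N^D.
\]
\end{theorem}

Joint intersectivity is necessary, as the sets $[N]^D\cap Q\Z^D$ show. For the progressions \eqref{E:prog}, the qualitative form of Theorem \ref{T:popular} is due to Frantzikinakis and Kra \cite{FKr06} when $D=1$ and to Frantzikinakis and Kuca \cite{FK25} in general.

Theorem \ref{T:popular} comes from a counting estimate that holds at most scales. Fix a family as in that theorem, and put $V_j=V(P_j)$ and $\CW=W(P_1)+\cdots+W(P_\ell)$. A fixed multiple of the lattice $\CW\cap\Z[n]$ lies in the $\Z$-span of the coordinates of the $P_j$. Hence the elements of this lattice have a common root modulo every positive integer. In particular, $\CW$ contains no nonzero constant, and $\ell\leq d$.

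Given $R\in\N$, define moduli $Q_k$ and lengths $M_k$ for the \emph{levels} $0\leq k\leq R+1$ by
\begin{equation}\label{E:scales}
Q_{R+1}=R!,\qquad Q_{k}=R!\,Q_{k+1}^d,\qquad M_0=1,\qquad M_{k+1}=(Q_0M_{k})^{d+2}.
\end{equation}
Higher levels are thus longer and have smaller moduli. For $k\in[R]$, choose a common root $r_k\in[0,Q_k)$ of $\CW\cap\Z[n]$ modulo $Q_k$, and let
\[
\Omega_k=r_k+Q_k\cdot[M_k].
\]
For a subspace $V\subseteq\Q^D$, fix a basis $b_1,\ldots,b_r$ of $V\cap\Z^D$ and let
\[
B_k(V)=\{Q_k(t_1b_1+\cdots+t_rb_r):\ t_i\in[M_k]\}.
\]
All functions on $\Z^D$ will be periodic, with norms defined by the mean value. We set
\[
\mathsf E_k(f|V)(x)=\E_{h,h'\in B_k(V)}f(x+h-h'),\qquad
\norm{f}_{V;k}=\Big\Vert\E_{h\in B_k(V)}f(\cdot+h)\Big\Vert_2.
\]

\begin{theorem}\label{T:count}
There exists $C=C(d,D)$ such that the following holds for all sufficiently large $R$. For all $\eps\in(0,1]$ and all $1$-bounded $f_1,\ldots,f_\ell$, the bound
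\begin{equation}\label{E:count}
\Big\Vert\E_{n\in\Omega_k}\prod_{j=1}^\ell f_j(\cdot+P_j(n))-\prod_{j=1}^\ell\mathsf E_{k+1}(f_j|V_j)\Big\Vert_1\leq\eps
\end{equation}
holds for all but at most $(2/\eps)^C$ levels $k\in[R]$.
\end{theorem}

Most of the work goes into the following norm control, from which Theorem \ref{T:count} follows by an energy pigeonholing in the spirit of \cite{PPS24}.

\begin{theorem}\label{T:control}
There exists $C=C(d,D)$ such that the following holds for all sufficiently large $R$. Let $\delta\in(0,1]$, let $f_1,\ldots,f_\ell$ be $1$-bounded, and let $S\subseteq[R]$ satisfy $|S|\geq(2/\delta)^C$. If
\[
\Big\Vert\E_{n\in\Omega_k}\prod_{j=1}^\ell f_j(\cdot+P_j(n))\Big\Vert_1\geq\delta\quad\text{for all }k\in S,
\]
then $\norm{f_j}_{V_j;\min S-1}\geq(\delta/2)^C$ for every $j\in[\ell]$.
\end{theorem}

The power saving of \cite{Ku24,Pel19} cannot be recovered over the integers, even for $D=1$ and distinct degrees.

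\begin{proposition}\label{P:lower}
For every $N\geq2$ there is a subset of $[N]$ of size at least $N\exp(-O(\sqrt{\log N}))$ that contains no progression $x,\ x+n+2n^2,\ x+2n+2n^3$ with $n\neq0$.
\end{proposition}

We do not know where the truth lies between Theorem \ref{T:bounds} and Proposition \ref{P:lower}. In the special cases treated in \cite{GMZ26,PP22,PPS24,SW25}, the polylogarithmic bounds of those papers remain stronger than ours.

The argument of \cite{Ku24} has three stages: control by a box norm, the box norm smoothing of Frantzikinakis and Kuca \cite{FK25}, and the degree lowering of Peluse \cite{Pel19}. Kravitz, Kuca and Leng \cite{KKLa} carried out the first stage over the integers, and their theorem is the only deep result that we quote.

The other two stages meet an obstruction with no analogue over $\F_p$. Consider \eqref{E:model} with $n\in[M]$. On a union of squares of side much larger than $M$, this pattern behaves like the corner $(x_1,x_2)$, $(x_1+n^2,x_2)$, $(x_1,x_2+n^2)$, and the count of corners is not governed by averages along lines. An inverse theorem can therefore only produce functions that are locally constant at length about $M$. To discard such a function from the average, as the induction requires, one needs it to be locally constant at length $M^2$.

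Our first idea is to work with many scales at once. Among $\delta^{-O(1)}$ dual functions that correlate with the same function, two correlate with each other. We can then apply the inverse theorem at the \emph{longer} scale to the dual function from the \emph{shorter} scale. The structure obtained in this way covers the whole range of the shorter progression. This is a finitary substitute, with polynomial losses, for the weak limits of dual functions used in ergodic theory \cite{Fr23,FK25}.

Each use of this device changes the dual function, so we cannot lower the degree of one fixed dual function repeatedly. Our second idea is to perform degree lowering by the same two transfers of control that are used for smoothing. These transfers need a second function. When only one is left, our third idea is to use instead the polynomial phase that twists the average.

The two-transfer (``ping-pong'') scheme is taken from \cite{FK25,Ku24}. He and Shao \cite{HS26} adapted it to vector polynomials over $\F_p$, with a different induction from ours.

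\subsection{Outline}
Section \ref{S:norms} collects the properties of box norms that we need. Section \ref{S:box} introduces twisted patterns and controls them by a single box norm. Section \ref{S:smoothing} contains the comparison of scales and the smoothing argument. Section \ref{S:lowering} lowers the degree and proves Theorem \ref{T:control}. The remaining results are proved in Section \ref{S:count}, and standard lemmas are kept in Appendix \ref{S:appendix}.

\subsection{Notation and conventions}
We write $[N]=\{1,\ldots,N\}$ and $e(t)=\exp(2\pi it)$. The distance from $t$ to $\Z$ is $\norm{t}_{\R/\Z}$, and $\CC$ is complex conjugation. For a subspace $U\subseteq\Q[n]$, its real span is $U_\R$. The symbol $\E_x$ denotes the mean value over $\Z^D$. We always put $P_0=0$.

Implied constants depend only on $d$, $D$, and the constants and list lengths in the hypotheses of the statement being proved. The parameter $R$ is taken sufficiently large in terms of the polynomials and subspaces that occur. There are finitely many of these, and they do not depend on $R$, on $\delta$ or on the functions.

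Many arguments involve $\delta\in(0,1]$ and a set $S\subseteq[R]$ with $|S|\geq(2/\delta)^C$. There we write $X\gtrsim1$ for $X\geq(\delta/2)^{O(1)}$, and we call a subset of a finite set \emph{dense} if its relative size is $\gtrsim1$. These exponents never depend on $C$, which is chosen last. Since $R\geq|S|$, errors $O(1/R)$ are then negligible against quantities $\gtrsim1$, and dense subsets of $S$ are large enough for earlier results to apply.

\section{Box norms at a scale}\label{S:norms}

\subsection{Basic definitions and properties}
For a level $\lambda\geq1$, let
\[
Z_\lambda=\{y\in Q_\lambda\Z:\ |y|\leq M_\lambda/Q_0\}.
\]
The next lemma says that shifts from lower levels are invisible at level $\lambda$.

\begin{lemma}\label{L:scales}
Let $V\subseteq\Q^D$ be a subspace, $P\in\CW^D$ and $k<\lambda$.
\begin{enumerate}[(i)]
\item We have $B_k(V)\subseteq Z_\lambda^D$. If $k\geq1$, then also $P(\Omega_k)\subseteq Z_\lambda^D$.
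\item If $y\in V\cap Z_\lambda^D$, then $|(B_\lambda(V)+y)\triangle B_\lambda(V)|\leq|B_\lambda(V)|/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $a\in\N$ with $aP\in\Z[n]^D$. For $n\in\Omega_k$ we have $aP(n)\equiv0\pmod{Q_k}$, and $aQ_\lambda$ divides $Q_k$ once $R\geq a$. So the elements of $P(\Omega_k)$ and of $B_k(V)$ lie in $Q_\lambda\Z^D$. They have size $O_{P,V}((Q_0M_k)^d)$, whereas $M_\lambda/Q_0\geq Q_0(Q_0M_k)^d$. This gives (i). In (ii), the coordinates of $y/Q_\lambda$ in the chosen basis are integers of size $O_V(M_\lambda/Q_0)$, and $Q_0\geq R!$.
\end{proof}

Let $h,h'\in(\Z^D)^s$ and $\omega\in\{0,1\}^s$. We let $h^\omega$ have $i$th entry $h_i$ if $\omega_i=0$ and $h_i'$ otherwise, and we put $\sigma(h)=h_1+\cdots+h_s$. For a complex function $f$ and a map $x\mapsto\Phi_x$ into a vector space, define
\[
\Delta_{h,h'}f(x)=\prod_{\omega}\CC^{|\omega|}f(x+\sigma(h^\omega)),\qquad
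\partial_{h,h'}\Phi_x=\sum_\omega(-1)^{|\omega|}\Phi_{x+\sigma(h^\omega)}.
\]
Both operations are the identity when $s=0$. For $s\geq1$ and finite nonempty sets $E_i\subseteq\Z^D$, the box norm is given by
\[
\norm{f}_{E_1,\ldots,E_s}^{2^s}=\E_x\E_{h,h'\in E_1\times\cdots\times E_s}\Delta_{h,h'}f(x).
\]
For a list $H=(H_1,\ldots,H_s)$ of subspaces, we put $B_k(H)=B_k(H_1)\times\cdots\times B_k(H_s)$ and $\norm{f}_{H;k}=\norm{f}_{B_k(H_1),\ldots,B_k(H_s)}$. For $s=1$ this agrees with the earlier definition.

Box norms are unchanged by conjugating $f$ or permuting the sets, and they satisfy the inductive formula
\begin{equation}\label{E:inductive}
\norm{f}_{E_1,\ldots,E_{s+t}}^{2^{s+t}}=\E_{h,h'\in E_1\times\cdots\times E_s}\norm{\Delta_{h,h'}f}_{E_{s+1},\ldots,E_{s+t}}^{2^t}\qquad(t\geq1).
\end{equation}
Suppose that $f$ is $1$-bounded and that $|(E_s+y)\triangle E_s|\leq|E_s|/R$ for every $y\in E'$. Then
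\begin{equation}\label{E:monotone}
\norm{f}_{E_1,\ldots,E_s}^{2^s}\leq\norm{f}_{E_1,\ldots,E_{s-1},E'}^{2^s}+O(1/R).
\end{equation}
Indeed, \eqref{E:inductive} reduces this to $s=1$. In that case $\E_{h\in E_1}f(x+h)=\E_{h\in E_1}\E_{y\in E'}f(x+h+y)+O(1/R)$, and averaging over $h$ does not increase the $L^2$ norm.

By Lemma \ref{L:scales}, \eqref{E:monotone} lets us lower the level of any entry of a box norm at a cost of $O(1/R)$. We mostly use this in the following form.

\begin{lemma}\label{L:collect}
Let $f$ be $1$-bounded, let $H$ be a list of $s\geq0$ subspaces, and let $\kappa\leq\lambda$. Suppose that for a proportion at least $\eta$ of the pairs $h,h'\in B_\lambda(H)$ there is a level $k\geq\kappa$ with $\norm{\Delta_{h,h'}f}_{V;k}\geq\eta$. Then $\norm{f}_{H,V;\kappa}^{2^{s+1}}\geq\eta^3-O(1/R)$.
\end{lemma}

\begin{proof}
Lower each $k$ to $\kappa$, average over $h,h'$ using \eqref{E:inductive}, and then lower $\lambda$ to $\kappa$.
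\end{proof}

\subsection{Inverse theorems in degrees one and two}

\begin{lemma}\label{L:inverse}
Let $g$ be $1$-bounded, $L\subseteq\Q^D$ a subspace and $\lambda\geq1$ a level.
\begin{enumerate}[(a)]
\item There is a $1$-bounded $u$ with $\E_xg(x)u(x)=\norm{g}_{L;\lambda}^2$ and
\[
\norm{u(\cdot+y)-u}_\infty\ll1/R\quad\text{for all }y\in L\cap Z_\lambda^D.
\]
\item There are a $1$-bounded $u$ and a periodic $\phi:\Z^D\to\R^D$ with $\E_xg(x)u(x)\geq2^{-D}\norm{g}_{L,L;\lambda}^4$ and
\[
\E_x|u(x+y)-e(\phi(x)\cdot y)u(x)|\ll1/R\quad\text{for all }y\in L\cap Z_\lambda^D.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $u=\mathsf E_\lambda(\overline g|L)$ and apply Lemma \ref{L:scales}(ii).

For (b), let $B=B_\lambda(L)$. Define $B^*\supseteq B+B$ in the same way as $B$, with $2M_\lambda$ in place of $M_\lambda$, and put
\[
\Gamma(x)=\max_\xi\Big|\E_{y\in B^*}g(x+y)e(\xi\cdot y)\Big|.
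\]
Fix $x,h_1',h_2'$ in the definition of $\norm{g}^4_{L,L;\lambda}$. What remains has the form $\E_{h_1,h_2\in B}g(x+h_1+h_2)a_1(h_1)a_2(h_2)$ with $a_1,a_2$ $1$-bounded. By Fourier inversion and Parseval's identity, its modulus is at most $\Gamma(x)|B^*|/|B|$. Hence $\norm{g}^4_{L,L;\lambda}\leq2^D\E_x\Gamma(x)$.

Extend the chosen basis of $L\cap\Z^D$ to a basis of $\Z^D$. In these coordinates one sees that there is a periodic set $\Lambda$ for which the tiles $\gamma+B^*$, $\gamma\in\Lambda$, partition $\Z^D$. The sets $\Lambda+y$, $y\in B^*$, also partition $\Z^D$. After translating $\Lambda$, we may therefore assume that the mean of $\Gamma$ on $\Lambda$ is at least $\E_x\Gamma(x)$.

Choose $\xi_\gamma$ and $|z_\gamma|=1$, periodically in $\gamma\in\Lambda$, so that $z_\gamma\E_{y\in B^*}g(\gamma+y)e(\xi_\gamma\cdot y)=\Gamma(\gamma)$. For $y\in B^*$, put $u(\gamma+y)=z_\gamma e(\xi_\gamma\cdot y)$ and $\phi(\gamma+y)=\xi_\gamma$. Then $\E_xg(x)u(x)\geq\E_x\Gamma(x)$. Finally, $u(x+y)=e(\phi(x)\cdot y)u(x)$ whenever $x$ and $x+y$ lie in the same tile. For $y\in L\cap Z_\lambda^D$, this fails for a proportion $O(1/R)$ of the points $x$.
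\end{proof}

The displayed properties of $u$ are preserved by conjugation and by bounded products. In (b), the frequencies $\phi$ change sign under conjugation and add under products.

\section{Control by a single box norm}\label{S:box}

The induction takes place in a larger class of averages. A \emph{twisted pattern} $\CP=(P_1,\ldots,P_\ell;U)$ consists of $\ell\geq0$ nonzero elements of $\CW^D$ and a subspace $U\subseteq\CW$, such that the sum
\[
U+W(P_1)+\cdots+W(P_\ell)
\]
is direct. In Sections \ref{S:box}--\ref{S:lowering}, the space $\CW$ and the sets $\Omega_k$ stay fixed, while $P_j$ and $V_j=V(P_j)$ refer to the twisted pattern at hand. The $P_j$ may have rational coefficients, but they are integer-valued on each $\Omega_k$ by Lemma \ref{L:scales}. For distinct $i,j\in\{0,\ldots,\ell\}$, the difference $P_i-P_j$ is nonzero. It is therefore nonconstant, since $\CW$ contains no nonzero constant. We denote its leading coefficient by $b_{ij}$.

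An \emph{input} for $\CP$ consists of $1$-bounded functions $f_0,\ldots,f_\ell$ and a periodic map $x\mapsto\Phi_x\in U_\R$, called the \emph{twist}. Its average at level $k$ is
\[
A_k(x)=f_0(x)\E_{n\in\Omega_k}e(\Phi_x(n))\prod_{j=1}^\ell f_j(x+P_j(n)).
\]
The input is \emph{$\delta$-large on $S$} if $\norm{A_k}_1\geq\delta$ for every $k\in S$.

A nonempty list $H$ of subspaces \emph{controls $\CP$ at $j\in[\ell]$} if there is a constant $C$ such that the following holds for all sufficiently large $R$. Whenever $\delta\in(0,1]$ and an input is $\delta$-large on a set $S\subseteq[R]$ with $|S|\geq(2/\delta)^C$, we have
\[
\norm{f_j}_{H;\min S-1}\geq(\delta/2)^C.
\]
We call $\CP$ \emph{good} if $(V_j)$ controls it at $j$ for every $j\in[\ell]$. This is vacuous for $\ell=0$. Theorem \ref{T:control} is the case $U=0$, $f_0=1$ of the following result.

\begin{proposition}\label{P:good}
Every twisted pattern is good, with a constant depending only on $d$ and $D$.
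\end{proposition}

Our starting point is the theorem of Kravitz, Kuca and Leng.

\begin{theorem}[{\cite[Theorem 1.6]{KKLa}}]\label{T:KKL}
For $d,l,D\in\N$ there exist $t,C\in\N$ with the following property. Let $T_0=0$, and let $T_1,\ldots,T_l\in\Z[z]^D$ have degree at most $d$ and coefficients bounded by $X\in\N$. Suppose that for $i\neq j$, the difference $T_j-T_i$ has degree $\nu_{ji}\geq1$ and leading coefficient $\beta_{ji}$. Let $K\geq C\delta^{-C}$ and $N\geq XK^d$. If $g_0,\ldots,g_l$ are $1$-bounded functions supported on $[N]^D$ and
\[
\Big|\sum_{x}\E_{z\in[K]}\prod_{j=0}^lg_j(x+T_j(z))\Big|\geq\delta N^D,
\]
then for every $j$ we have $\sum_x\E_{h,h'\in E}\Delta_{h,h'}g_j(x)\geq C^{-1}\delta^CN^D$. Here $E$ is the product of the progressions $\beta_{ji}\cdot\{-K^{\nu_{ji}},\ldots,K^{\nu_{ji}}\}$, $i\neq j$, each taken $t$ times.
\end{theorem}

\begin{proposition}\label{P:box}
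Let $\CP$ be a twisted pattern and $m\in[\ell]$. Then $\CP$ is controlled at $m$ by a list of $O(1)$ lines, each of the form $\Q b_{mi}$ with $i\in\{0,\ldots,\ell\}\setminus\{m\}$.
\end{proposition}

\begin{proof}
Let an input be $\delta$-large on $S$, and put $k=\min S$. Multiplying $f_0$ by a unimodular function, we may assume that $\E_xA_k(x)\geq\delta$.

We encode the twist in an extra variable $w\in\Z$. The identity $i!\,z^i=\sum_{a=0}^i(-1)^{i-a}\binom ia(w+az)^i$ gives real polynomials $\Psi_{x,0},\ldots,\Psi_{x,d}$ with
\[
\Phi_x(r_k+Q_kz)=\sum_{a=0}^d\Psi_{x,a}(w+az)\quad\text{for all }w,z.
\]
Consider the following pattern in $\Z^{D+1}$:
\begin{itemize}
\item the function $(x,w)\mapsto f_0(x)e(\Psi_{x,0}(w))$ at the position $0$;
\item the functions $(x,w)\mapsto e(\Psi_{x,a}(w))$ at the positions $(0,az)$, for $a\in[d]$;
\item the functions $(x,w)\mapsto f_j(x)$ at the positions $(P_j(r_k+Q_kz),0)$, for $j\in[\ell]$.
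\end{itemize}
These positions have integer coefficients for large $R$, and their differences are nonconstant. The average of the pattern over $z\in[M_k]$ equals $A_k(x)$ for every $w$.

Restrict the functions to $[N]^{D+1}$, apply Theorem \ref{T:KKL} with $K=M_k\geq R$, and let $N\to\infty$. Since $f_m$ does not depend on $w$, we obtain $\norm{f_m}_{E_1,\ldots,E_s}\gtrsim1$, where $s=O(1)$ and each of the sets has the form
\[
E=Q_k^\nu b_{mi}\cdot\{-M_k^\nu,\ldots,M_k^\nu\},\qquad\nu=\deg(P_m-P_i).
\]
The positions $(0,az)$ contribute the set with $i=0$, because $\deg P_m\geq1$.

Since $Q_{k-1}=R!\,Q_k^d$, every element of $B_{k-1}(\Q b_{mi})$ is an integer multiple of $Q_k^\nu b_{mi}$. The multiplier has size $O_{\CP}(Q_0M_{k-1})$, which is at most $M_k/R$. By \eqref{E:monotone}, we may replace each $E$ by $B_{k-1}(\Q b_{mi})$.
\end{proof}

\section{Passing to a Gowers norm control}\label{S:smoothing}

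\subsection{A model example}
We first sketch the argument for \eqref{E:model}, writing $v_1,v_2$ for the coordinate vectors. Pretend that the single line $\Q(v_2-v_1)$ controls the pattern at the index $2$.

Suppose that the average is large at many levels. We replace $f_2$ by a dual function formed at low levels and test it in the averages at high levels. It then correlates with a function $u$ that is invariant along $v_2-v_1$ at a high level. At the low levels this gives
\[
u(x+v_2(n^2+n))\approx u(x+v_1(n^2+n)),
\]
so we reach a simpler pattern in which both shifts point along $v_1$. By induction, $\Q v_1$ controls the original pattern at the index $1$. This is the \emph{ping} step.

The control just obtained is at a level below those of the averages, so it does not directly allow us to discard $f_1$. We therefore compare scales again, now for the dual function of $f_1$. This replaces $f_1$ by a function that is invariant along $v_1$ at a high level, and such a function can be discarded at the low levels. What remains is a two-point pattern, which is controlled by $\Q v_2$. This is the \emph{pong} step.

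\subsection{Comparing two scales}

\begin{lemma}\label{L:blocks}
Let $|S|\geq(2/\delta)^C$ with $C$ large. Let $f$ and $g_k$, $k\in S$, be $1$-bounded functions with $\E_xg_k(x)f(x)\geq\delta$ for all $k\in S$. Then there are dense sets $S^-,S^+\subseteq S$ with $\max S^-<\min S^+-1$ such that $g=\E_{k\in S^-}g_k$ satisfies
\[
|\E_xg_k(x)\overline{g(x)}|\geq\delta^2/4\quad\text{for all }k\in S^+.
\]
\end{lemma}

\begin{proof}
Let $t=\lceil2/\delta^2\rceil$. Inside the larger parity class of $S$, choose blocks $S_1<\cdots<S_t$, each of size at least $|S|/4t$. Put $G_a=\E_{k\in S_a}g_k$. By the Cauchy--Schwarz inequality,
\[
\delta^2\leq\Big\Vert\E_{a\in[t]}G_a\Big\Vert_2^2\leq\frac1t+\max_{a<a'}|\langle G_{a'},G_a\rangle|.
\]
So $|\langle G_{a'},G_a\rangle|\geq\delta^2/2$ for some $a<a'$. Take $S^-=S_a$, and let $S^+$ consist of those $k\in S_{a'}$ for which $|\langle g_k,G_a\rangle|\geq\delta^2/4$.
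\end{proof}

A \emph{move at $m\in[\ell]$} is a pair $(T,\CP')$ of one of the following two types.
\begin{enumerate}[(a)]
\item $T=(L)$ for a subspace $L$. The pattern $\CP'$ is obtained by replacing $P_m$ with some $P_m'\in W(P_m)^D$ satisfying $V(P_m-P_m')\subseteq L$. The index $m$ is deleted if $P_m'=0$.
\item $T=(V_m,V_m)$. The pattern $\CP'$ is obtained by deleting the index $m$ and replacing $U$ with $U+W(P_m)$.
\end{enumerate}
In both cases $\CP'$ is a twisted pattern. The next lemma underlies all our transfers of control.

\begin{lemma}\label{L:move}
Let $(T,\CP')$ be a move at $m$, and let $H$ be a possibly empty list such that $(H,T)$ controls $\CP$ at $m$. Suppose that an input is $\delta$-large on $S$, where $|S|\geq(2/\delta)^C$ with $C$ large. Then there are a level $\lambda\geq\min S$, a number $\delta'\gtrsim1$ and a dense set of pairs $h,h'\in B_\lambda(H)$ with the following property. For each of these pairs there is an input for $\CP'$ that is $\delta'$-large on a dense subset of $S$ and satisfies
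\[
f_j'=\Delta_{h,h'}f_j\quad(0\leq j\leq\ell,\ j\neq m),\qquad\Phi'_x-\partial_{h,h'}\Phi_x\in W(P_m)_\R.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: structure at a high level.}
For $k\in S$, choose a $1$-bounded $c_k$ with $c_kA_k=|A_k|$. For $n\in\Omega_k$, define $G_{k,n}$ by
\[
G_{k,n}(x+P_m(n))=c_k(x)f_0(x)e(\Phi_x(n))\prod_{j\in[\ell]\setminus\{m\}}f_j(x+P_j(n)),
\]
and let $F_k=\E_{n\in\Omega_k}G_{k,n}$ be the dual function. Write $A_k[g]$ for the average with $g$ in place of $f_m$. Then $\E_xF_k(x)g(x)=\E_xc_k(x)A_k[g](x)$ for every $g$. In particular, $\E_xF_k(x)f_m(x)\geq\delta$.

Lemma \ref{L:blocks} gives sets $S^-,S^+$ such that $F=\E_{k\in S^-}F_k$ satisfies $\Vert A_k[\overline F]\Vert_1\geq\delta^2/4$ for all $k\in S^+$. The control hypothesis, applied on $S^+$, yields
\[
\norm{F}_{H,T;\lambda}\gtrsim1,\qquad\text{where }\lambda=\min S^+-1>\max S^-.
\]

\textbf{Step 2: dual-difference interchange.}
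By \eqref{E:inductive}, there is $h^*\in B_\lambda(H)$ such that
\[
\E_{h\in B_\lambda(H)}\norm{\Delta_{h,h^*}F}_{T;\lambda}^{2^{|T|}}\gtrsim1.
\]
Apply the part of Lemma \ref{L:inverse} that matches the type of the move. We get functions $u_h$ with
\[
\E_h\E_x\Delta_{h,h^*}F(x)\,u_h(x)\gtrsim1.
\]
Apart from $F(x+\sigma(h))$, every factor of $\Delta_{h,h^*}F(x)$ is independent of some $h_i$. Expand that one factor as an average over $k\in S^-$ and $n\in\Omega_k$, and apply Lemma \ref{L:CS} with $\theta=(k,n,x)$. With $u_{h,h'}=\prod_\omega\CC^{|\omega|}u_{h^\omega}$, this gives
\[
\Big|\E_{h,h'}\E_{k\in S^-}\E_{n\in\Omega_k}\E_x\Delta_{h,h'}G_{k,n}(x)\,u_{h,h'}(x)\Big|\gtrsim1.
\]
Substitute $x\mapsto x+P_m(n)$ and discard the factor $\Delta_{h,h'}c_k(x)$. Writing $f_j'=\Delta_{h,h'}f_j$, we obtain
\begin{equation}\label{E:interchanged}
\E_{h,h'}\E_{k\in S^-}\E_x\Big|f_0'(x)\E_{n\in\Omega_k}e(\partial_{h,h'}\Phi_x(n))\,u_{h,h'}(x+P_m(n))\prod_{j\in[\ell]\setminus\{m\}}f'_j(x+P_j(n))\Big|\gtrsim1.
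\end{equation}

\textbf{Step 3: using the structure at the low levels.}
Every $k\in S^-$ is smaller than $\lambda$, so Lemma \ref{L:scales}(i) applies to all $n$ in \eqref{E:interchanged}.

For a move of type (a), we have $P_m(n)-P_m'(n)\in L\cap Z_\lambda^D$. So we may replace $u_{h,h'}(x+P_m(n))$ by $u_{h,h'}(x+P_m'(n))$, with an error $O(1/R)$. Take $\Phi'=\partial_{h,h'}\Phi$. If $P_m'\neq0$, take $f_m'=u_{h,h'}$; otherwise discard the factor $u_{h,h'}(x)$.

For a move of type (b), we have $P_m(n)\in V_m\cap Z_\lambda^D$. Let $\phi_{h,h'}$ be the frequency of $u_{h,h'}$. We may replace $u_{h,h'}(x+P_m(n))$ by $e(\phi_{h,h'}(x)\cdot P_m(n))u_{h,h'}(x)$, again with an error $O(1/R)$. Discard $u_{h,h'}(x)$ and take $\Phi'_x=\partial_{h,h'}\Phi_x+\phi_{h,h'}(x)\cdot P_m$.

In both cases, the averages $A'_k$ of the new input satisfy $\E_{h,h'}\E_{k\in S^-}\norm{A_k'}_1\gtrsim1$. The lemma follows by pigeonholing first in $(h,h')$ and then in $k$.
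\end{proof}

\begin{corollary}\label{C:transfer}
Let $(T,\CP')$ be a move at $m$ with $\CP'$ good. If $(H,T)$ controls $\CP$ at $m$, then $(H,V_i)$ controls $\CP$ at every $i\in[\ell]\setminus\{m\}$.
\end{corollary}

\begin{proof}
Apply the goodness of $\CP'$ to the inputs given by Lemma \ref{L:move}. For a dense set of $h,h'\in B_\lambda(H)$, we get $\norm{\Delta_{h,h'}f_i}_{V_i;k}\gtrsim1$ at some level $k\geq\min S-1$. Now use Lemma \ref{L:collect}.
\end{proof}

\subsection{Patterns with one polynomial}
Corollary \ref{C:transfer} says nothing when $\ell=1$. In this case we pass information to the twist and back.

\begin{lemma}\label{L:one}
Let $\ell=1$, and let $(T,\CP')$ be a move at $1$ with $\CP'$ good. If $(H,T)$ controls $\CP$ at $1$, then so does $(H,V_1)$.
\end{lemma}

\begin{proof}
Let an input be $\delta$-large on $S$. Apply Lemma \ref{L:blocks} with $g_k=|A_k|$ and $f=1$, and put $g=\E_{k\in S^-}|A_k|$. The input with $gf_0$ in place of $f_0$ is then $\delta^2/4$-large on $S^+$.

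\textbf{Step 1 (ping): derivatives of the twist are trivial at low levels.}
Apply Lemma \ref{L:move} to this input on $S^+$, obtaining a level $\lambda\geq\min S^+$. If $\CP'$ still contains a polynomial $P_1'$, then $(V(P_1'))$ controls $\CP'$. In that case, apply Lemma \ref{L:move} once more to each resulting input, with the empty list and the move of type (a) that deletes $P_1'$.

Either way, no polynomial remains. Note that $|\Delta_{h,h'}(gf_0)(x)|\leq g(x+\sigma(h))$. So for a dense set of $h,h'\in B_\lambda(H)$, there are $k\in S^+$ and $\Psi_x\in W(P_1)_\R$ such that
\[
\E_xg(x+\sigma(h))\Big|\E_{n\in\Omega_k}e\big(\partial_{h,h'}\Phi_x(n)+\Psi_x(n)\big)\Big|\gtrsim1.
\]
Call a real polynomial \emph{flat} if its values on $\bigcup_{k\in S^-}\Omega_k$ are within $1/R$ of integers. Since $U\cap W(P_1)=0$, Corollary \ref{C:Weyl}(i) shows that $\partial_{h,h'}\Phi_x$ is flat whenever the exponential sum above has modulus $\gtrsim1$. Pigeonholing in $h'$, we find $h^*$ such that
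\begin{equation}\label{E:flat}
\E_{h\in B_\lambda(H)}\E_xg(x+\sigma(h))\,u_h(x)\gtrsim1,
\end{equation}
where $u_h(x)$ is the indicator of the event that $\partial_{h,h^*}\Phi_x$ is flat.

\textbf{Step 2 (pong): removing the twist.}
With $c_kA_k=|A_k|$ as before, we have
\[
g(y)=\E_{k\in S^-}\E_{n\in\Omega_k}e(\Phi_y(n))G_{k,n}(y),\qquad G_{k,n}(y)=c_k(y)f_0(y)f_1(y+P_1(n)).
\]
Insert this into \eqref{E:flat}. The difference $\Phi_{x+\sigma(h)}-\partial_{h,h^*}\Phi_x$ is a sum of terms, each independent of some $h_i$. Moreover, $e(\partial_{h,h^*}\Phi_x(n))=1+O(1/R)$ wherever $u_h(x)\neq0$. We may therefore replace $e(\Phi_{x+\sigma(h)}(n))$ by a product of unimodular factors, each independent of some $h_i$.

Lemma \ref{L:CS}, with $\theta=(k,n,x)$, removes these factors. After we discard the factors that do not depend on $n$, it leaves
\[
\E_{h,h'\in B_\lambda(H)}\E_{k\in S^-}\Big\Vert\E_{n\in\Omega_k}\Delta_{h,h'}f_1(\cdot+P_1(n))\Big\Vert_1\gtrsim1.
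\]
These averages are untwisted. By Corollary \ref{C:Weyl}(ii), for a dense set of $(h,h')$ there is $k\in S^-$ with $\norm{\Delta_{h,h'}f_1}_{V_1;k-1}\gtrsim1$. Lemma \ref{L:collect} completes the proof.
\end{proof}

\subsection{The induction scheme}
For $\nu\in[d+1]$ and $i,j\in\{0,\ldots,\ell\}$, write $i\sim_\nu j$ if $P_i$ and $P_j$ have the same coefficients in all degrees at least $\nu$. The relation $\sim_{d+1}$ has a single class, and the classes of $\sim_1$ are singletons. Let $N_\nu$ be the number of unordered pairs of distinct indices related by $\sim_\nu$. The \emph{complexity} of $\CP$ is the tuple
\[
\Big(\ell,\ \sum_{j=1}^\ell\dim V_j,\ -N_d,\ \ldots,\ -N_1\Big),
\]
ordered lexicographically. It takes $O_d(1)$ values. We say that a move $(T,\CP')$ is \emph{simplifying} if $\CP'$ has smaller complexity than $\CP$. Any move that deletes an index is simplifying.

\begin{lemma}\label{L:select}
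If $\ell\geq1$, there is $m\in[\ell]$ with the following property. For every $i\in\{0,\ldots,\ell\}\setminus\{m\}$, there is a simplifying move of type (a) at $m$ with $L=\Q b_{mi}$.
\end{lemma}

\begin{proof}
Call an index $j$ \emph{$\nu$-free} if $W(P_j)$ contains a polynomial of degree exactly $\nu$. The index $0$ is never $\nu$-free. We choose nested classes
\[
\{0,\ldots,\ell\}=I_{d+1}\supseteq I_d\supseteq\cdots\supseteq I_1=\{m\},
\]
each containing a nonzero index, as follows. Split $I_{\nu+1}$ into $\sim_\nu$-classes. If some of them consist entirely of $\nu$-free indices, let $I_\nu$ be a smallest such class. Otherwise let $I_\nu$ be any of them that contains a nonzero index.

Fix $i\neq m$, and put $b=b_{mi}$ and $\nu=\deg(P_m-P_i)$. The $\sim_\nu$-class $I'$ of $i$ lies in $I_{\nu+1}$ and differs from $I_\nu$.

Suppose first that $b\in V_m$. Take a linear functional $\theta$ with $\theta(b)=1$, and let $P_m'=P_m-\theta(P_m)b$. Then $V(P_m')$ is the image of $V_m$ under a projection with kernel $\Q b$. Its dimension is smaller than that of $V_m$, so the move is simplifying.

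Suppose now that $b\notin V_m$. Take a linear functional $\theta$ that vanishes on $V_m$ and has $\theta(b)=1$. For every $i'\in I'$, the polynomial $\theta(P_{i'})=-\theta(P_m-P_{i'})$ has degree exactly $\nu$. Thus $I'$ consists of $\nu$-free indices. By our choice, so does $I_\nu$, and $|I_\nu|\leq|I'|$.

Pick a monic $q\in W(P_m)$ of degree $\nu$, and let $P_m'=P_m-qb$. Since $W(P_m')\subseteq W(P_m)$, the first two entries of the complexity do not increase. The coefficients of degree above $\nu$ are unchanged, and hence so are $N_d,\ldots,N_{\nu+1}$. The index $m$ moves from $I_\nu$ to $I'$, so $N_\nu$ increases by $|I'|-|I_\nu|+1\geq1$.
\end{proof}

We prove Proposition \ref{P:good} by induction on the complexity. Until the end of Section \ref{S:lowering}, we fix $\CP$ with $\ell\geq1$ and assume that all twisted patterns of smaller complexity are good.

\begin{proposition}\label{P:replace}
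Let $(T,\CP')$ be a simplifying move at $m$. If $(H,T)$ controls $\CP$ at $m$, then so does $(H,V_m)$.
\end{proposition}

\begin{proof}
For $\ell=1$ this is Lemma \ref{L:one}. For $\ell\geq2$, pick $i\in[\ell]\setminus\{m\}$. By Corollary \ref{C:transfer}, the list $(H,V_i)$ controls $\CP$ at $i$. Now apply Corollary \ref{C:transfer} to the move of type (a) at $i$ with $L=V_i$ and $P_i'=0$. This move is simplifying, so $(H,V_m)$ controls $\CP$ at $m$.
\end{proof}

\begin{corollary}[Gowers norm control]\label{C:Gowers}
There are $m\in[\ell]$ and $s=O(1)$ such that the list of $s$ copies of $V_m$ controls $\CP$ at $m$.
\end{corollary}

\begin{proof}
Take $m$ from Lemma \ref{L:select} and the list of lines from Proposition \ref{P:box}. By Proposition \ref{P:replace}, we may replace these lines by $V_m$ one at a time.
\end{proof}

\section{Degree lowering}\label{S:lowering}

Degree lowering is now a further application of Proposition \ref{P:replace}.

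\begin{proof}[Proof of Proposition \ref{P:good}]
Take $m$ and $s$ from Corollary \ref{C:Gowers}. The move of type (b) at $m$ deletes an index, so it is simplifying. Hence Proposition \ref{P:replace} replaces two copies of $V_m$ by one. After $s-1$ such steps, $(V_m)$ controls $\CP$ at $m$.

Next, apply Corollary \ref{C:transfer} with $H$ empty and the move of type (a) given by $L=V_m$ and $P_m'=0$. It shows that $(V_i)$ controls $\CP$ at every $i\in[\ell]\setminus\{m\}$. Thus $\CP$ is good.

We have used $O(1)$ steps. The constant produced by each step depends only on $d$, $D$, the lengths of the lists and the constants already obtained. Since the complexity takes $O_d(1)$ values, the final constant depends only on $d$ and $D$.
\end{proof}

\section{Counting estimates and bounds}\label{S:count}

We return to the family $P_1,\ldots,P_\ell$ fixed in the introduction.

\begin{proof}[Proof of Theorem \ref{T:count}]
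The operator $\mathsf E_k(\cdot|V_j)$ has the Fourier multiplier
\[
\mu_{j,k}(\xi)=\Big|\E_{h\in B_k(V_j)}e(\xi\cdot h)\Big|^2\in[0,1],
\]
and $\norm{f}_{V_j;k}^2=\sum_\xi|\widehat f(\xi)|^2\mu_{j,k}(\xi)$. For $\kappa<\lambda$, Lemma \ref{L:scales} gives
\begin{equation}\label{E:multiplier}
\mu_{j,\lambda}\,\mu_{j,\kappa}=\mu_{j,\lambda}+O(1/R),\qquad\text{and hence}\qquad\mu_{j,\lambda}\leq\mu_{j,\kappa}+O(1/R).
\end{equation}

Let $S$ be the set of levels at which \eqref{E:count} fails, and suppose that $|S|>(2/\eps)^C$. Let $t=\lceil(2/\eps)^{C'}\rceil$, where $C'$ is large and $C$ is large in terms of $C'$. Inside the larger parity class of $S$, choose blocks $S_1<\cdots<S_t$, each of size at least $|S|/4t$. The intervals $[\min S_a-1,\max S_a+1]$ have disjoint interiors.

By \eqref{E:multiplier}, each $\norm{f_j}^2_{V_j;k}\in[0,1]$ is nonincreasing in $k$ up to an error $O(1/R)$. So there is a block $S_a$ for which $\kappa=\min S_a-1$ and $\lambda=\max S_a+1$ satisfy
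\[
\norm{f_j}_{V_j;\kappa}^2-\norm{f_j}_{V_j;\lambda}^2\ll1/t\quad\text{for all }j\in[\ell].
\]
Put $F_j=\mathsf E_\lambda(f_j|V_j)$. For $k\in S_a$, \eqref{E:multiplier} shows that both $(1-\mu_{j,\lambda})^2\mu_{j,\kappa}$ and $(\mu_{j,k+1}-\mu_{j,\lambda})^2$ are at most $\mu_{j,\kappa}-\mu_{j,\lambda}+O(1/R)$. Therefore
\begin{equation}\label{E:stable}
\norm{f_j-F_j}_{V_j;\kappa}^2\ll1/t,\qquad\norm{\mathsf E_{k+1}(f_j|V_j)-F_j}_2^2\ll1/t.
\end{equation}
By Lemma \ref{L:scales}, we also have $F_j(x+P_j(n))=F_j(x)+O(1/R)$ for $n\in\Omega_k$ and $k\in S_a$. Since \eqref{E:count} fails on $S_a$, it follows that
\[
\Big\Vert\E_{n\in\Omega_k}\Big(\prod_jf_j(\cdot+P_j(n))-\prod_jF_j(\cdot+P_j(n))\Big)\Big\Vert_1\geq\eps/2\quad\text{for all }k\in S_a.
\]

Telescope this difference and pigeonhole in $j$. We find $j$ such that the average formed from
\[
F_1,\ \ldots,\ F_{j-1},\ (f_j-F_j)/2,\ f_{j+1},\ \ldots,\ f_\ell
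\]
has $L^1$ norm at least $\eps/4\ell$ for at least $|S_a|/\ell$ levels $k\in S_a$. Theorem \ref{T:control} and \eqref{E:monotone} give $\norm{f_j-F_j}^2_{V_j;\kappa}\geq(\eps/2)^{O(1)}$, with an exponent independent of $C'$. For large $C'$ this contradicts \eqref{E:stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:popular}]
Let $C_1$ be the constant of Theorem \ref{T:count}, and put $R=\lfloor(4/\eps)^{C_1}\rfloor+1$. This is sufficiently large when $\eps$ is sufficiently small. By \eqref{E:scales}, we have $\log\log M_{R+1}\ll R$. So $N\geq M_{R+1}$ if $C$ is large enough.

Let $f$ be the indicator function of $A+N\Z^D$. By Theorem \ref{T:count} with $\eps/2$ in place of $\eps$, and by Lemma \ref{L:Chu}, there is $k\in[R]$ with
\[
\E_{n\in\Omega_k}\E_xf(x)\prod_jf(x+P_j(n))\geq\E_xf(x)\prod_j\mathsf E_{k+1}(f|V_j)(x)-\frac\eps2\geq\alpha^{\ell+1}-\frac\eps2.
\]
Choose $n\in\Omega_k$ for which the inner average is at least this large. By Lemma \ref{L:scales}, the coordinates of each $P_j(n)$ have size at most $N/Q_0$. So some $x+P_j(n)$ leaves $[N]^D$ for a proportion at most $\ell D/Q_0\leq\eps/2$ of the points $x\in[N]^D$. This gives the required count. Finally, $n\geq R!$ exceeds every integer zero of the differences $P_i-P_j$, so the points are distinct.
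\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bounds}]
The family $P_j=v_jp_j$ is block independent and has the common root $0$. Apply Theorem \ref{T:popular} with $\eps=(\log\log N)^{-1/C}$, and take $c=1/(C(d+2))$. Since $\ell\leq d$, any density $\alpha\geq(\log\log N)^{-c}$ satisfies $\alpha^{\ell+1}>\eps$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lower}]
Let $m_i=2^i$. By Behrend's construction \cite{Be46}, there is a set $Y_i\subseteq\{0,\ldots,2^{m_i-1}-1\}$ of size at least $2^{m_i}\exp(-O(\sqrt{m_i}))$ with no nontrivial three-term arithmetic progression. Since $Y_i$ lies in half of a period, it has no such progression modulo $2^{m_i}$ either.

Let $I$ be minimal with $m_I>\log_2N$. Choose $s_i\in\Z/2^{m_i}\Z$ independently and uniformly at random, and put
\[
A=\{x\in[N]:\ (x+s_i)\bmod2^{m_i}\in Y_i\text{ for all }0\leq i\leq I\}.
\]
The expected density of $A$ is at least $\exp(-O(\sum_{i\leq I}\sqrt{m_i}))=\exp(-O(\sqrt{\log N}))$.

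Suppose that $x,\ x+n+2n^2,\ x+2n+2n^3\in A$ with $n\neq0$. Then $|n|<N$. Let $2^a$ be the largest power of $2$ dividing $n$, and let $i\leq I$ be minimal with $m_i>a$. Then $m_i\leq2a+1$, so $2n^2\equiv2n^3\equiv0$ and $n\not\equiv0\pmod{2^{m_i}}$. After the shift by $s_i$, the three points form a nontrivial arithmetic progression in $Y_i$ modulo $2^{m_i}$, a contradiction.
\end{proof}

\appendix
\section{Standard technical lemmas}\label{S:appendix}

The first lemma is the form of the dual-difference interchange \cite{Ku24,PP24} that we use.

\begin{lemma}\label{L:CS}
Let $\theta$ range over a finite probability space, and let $E=E_1\times\cdots\times E_s$ with $s\geq0$. Let $G_\theta$ and $a_{\theta,1},\ldots,a_{\theta,s}$ be $1$-bounded functions on $E$, with $a_{\theta,i}$ independent of $h_i$. Then
\[
\Big|\E_\theta\E_{h\in E}G_\theta(h)\prod_{i=1}^sa_{\theta,i}(h)\Big|^{2^s}\leq\Big|\E_\theta\E_{h,h'\in E}\prod_{\omega\in\{0,1\}^s}\CC^{|\omega|}G_\theta(h^\omega)\Big|.
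\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality $s$ times. The $i$th application doubles $h_i$ and removes all copies of $a_{\theta,i}$.
\end{proof}

\begin{lemma}\label{L:Weyl}
Let $q_1,\ldots,q_r\in\CW$ be linearly independent, and let $\phi_1,\ldots,\phi_r\in\R$. Let $k\in[R]$ and $R\geq(2/\delta)^C$ with $C$ large. If $|\E_{n\in\Omega_k}e(\sum_t\phi_tq_t(n))|\geq\delta$, then $\norm{\phi_ty}_{\R/\Z}\leq R^{-2}$ for all $t$ and all $y\in Q_{k-1}\Z$ with $|y|\leq(Q_0M_{k-1})^{d+1}$.
\end{lemma}

\begin{proof}
Write $\sum_t\phi_tq_t(n)=\sum_i\beta_in^i=\sum_i\gamma_i(n-r_k)^i$. By Weyl's inequality \cite[Proposition 4.3]{GT12}, there is a positive integer $q\leq(2/\delta)^{O(1)}$ with
\[
\Vert qQ_k^i\gamma_i\Vert_{\R/\Z}\leq(2/\delta)^{O(1)}M_k^{-i}\quad\text{for all }i\in[d].
\]
We have $\beta_i=\sum_{j\geq i}\binom ji(-r_k)^{j-i}\gamma_j$ and $0\leq r_k<Q_k$. Hence $\Vert qQ_k^d\beta_i\Vert_{\R/\Z}\leq(2/\delta)^{O(1)}Q_k^d/M_k$ for $i\in[d]$.

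The $q_t$ are linearly independent modulo constants. So there is $a\in\N$ such that each $a\phi_t$ is an integer combination of $\beta_1,\ldots,\beta_d$, where $a$ and the coefficients depend only on $q_1,\ldots,q_r$. Since $a,q\leq R/2$, the product $aq$ divides $R!$. Thus $y$ is a multiple of $aqQ_k^d$, and
\[
\norm{\phi_ty}_{\R/\Z}\ll_{q_1,\ldots,q_r}(2/\delta)^{O(1)}|y|/M_k\leq(2/\delta)^{O(1)}/Q_0.
\]
The claim follows because $Q_0\geq R!$.
\end{proof}

\begin{corollary}\label{C:Weyl}
Let $k\in[R]$ and $R\geq(2/\delta)^C$ with $C$ large.
\begin{enumerate}[(i)]
\item Let $U,U'\subseteq\CW$ be subspaces with $U\cap U'=0$, and let $\Phi\in U_\R$ and $\Psi\in U'_\R$. If $|\E_{n\in\Omega_k}e(\Phi(n)+\Psi(n))|\geq\delta$, then $\norm{\Phi(n)}_{\R/\Z}\leq1/R$ for all $n\in\Omega_{k'}$ with $k'<k$.
\item Let $P\in\CW^D$ be nonzero and $f$ be $1$-bounded. If $\Vert\E_{n\in\Omega_k}f(\cdot+P(n))\Vert_1\geq\delta$, then $\norm{f}_{V(P);k-1}\geq\delta/2$.
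\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Lemma \ref{L:Weyl} to the union of fixed bases of $U$ and $U'$ consisting of integer polynomials. On $\Omega_{k'}$, these polynomials take values in $Q_{k-1}\Z$ of size at most $(Q_0M_{k-1})^{d+1}$.

For (ii), Parseval's identity shows that the frequencies $\xi$ with $|\E_{n\in\Omega_k}e(\xi\cdot P(n))|\geq\delta/2$ contribute at least $3\delta^2/4$ to $\sum_\xi|\widehat f(\xi)|^2$. Write $P=\sum_tq_tb_t$ in the chosen basis of $V(P)\cap\Z^D$. The $q_t$ are linearly independent, so Lemma \ref{L:Weyl} applies with $\phi_t=\xi\cdot b_t$. It gives $|\E_{h\in B_{k-1}(V(P))}e(\xi\cdot h)|^2\geq1/2$ for each of these frequencies. Hence $\norm{f}^2_{V(P);k-1}\geq3\delta^2/8$.
\end{proof}

The last lemma is a variant of an inequality of Chu \cite{Chu11}.

\begin{lemma}\label{L:Chu}
If $f\geq0$ is periodic, then $\E_xf(x)\prod_{j=1}^\ell\mathsf E_k(f|V_j)(x)\geq(\E_xf(x))^{\ell+1}$.
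\end{lemma}

\begin{proof}
By continuity, we may assume that $f>0$. Put $g_j=\mathsf E_k(f|V_j)$ and $s_j=\E_{h\in B_k(V_j)}f(\cdot+h)$, so that $g_j(x)=\E_{h\in B_k(V_j)}s_j(x-h)$. By the convexity of $t\mapsto1/t$,
\[
\E_x\frac{f(x)}{g_j(x)}\leq\E_x\E_{h\in B_k(V_j)}\frac{f(x+h)}{s_j(x)}=1.
\]
Now apply H\"older's inequality to $f=(f\prod_jg_j)^{1/(\ell+1)}\prod_j(f/g_j)^{1/(\ell+1)}$.
\end{proof}

\end{document}
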